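\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Localization of Two Interacting Particles in the Plane\\ at Arbitrary Disorder}
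\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two quantum particles on $\Z^2$ in an iid random potential. They are coupled by a finite-range interaction whose values carry Cauchy distributed fluctuations of arbitrarily small width. We prove that the pair is spectrally and dynamically localized at all energies, for every strength and sign of the interaction, if the potential has a Cauchy component of any strength. The same holds for a general potential whenever a single particle is completely localized. The transition amplitudes are bounded uniformly in time and decay faster than any power of the Hausdorff distance. The result follows from a localization theorem for planar random matrices with heavy-tailed, dependent entries of infinite range, which we prove by adapting a scattering method recently introduced for one particle. The case of a non-random interaction is not settled here.
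\\[2ex]
(2020 Mathematics Subject Classification: 47B80, 82B44)
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{On interacting particles in two dimensions}

For a fixed number of particles in a random potential, Anderson localization is known to survive a short-range interaction in two perturbative situations. One is that of sufficiently large disorder. The other is that of a sufficiently weak interaction between particles which are individually localized at all energies. These results are due to Chulaevsky and Suhov \cite{CS} and to Aizenman and Warzel \cite{AW}; see also \cite{KN}. They leave open whether, outside those regimes, an interaction can produce transport of which a single particle is incapable.

The question is already contentious for two particles. Shepelyansky \cite{Sh} and Imry \cite{Im} argued that a pair may travel much farther than either of its constituents. This makes the plane the delicate case, since there one-particle states are expected to be only marginally localized \cite{AALR}. Ortu\~no and Cuevas \cite{OC} reported numerical evidence for an interaction-induced transition to extended pair states in two dimensions. Two decades later Stellin and Orso \cite{SO} attributed that evidence to finite-size effects, and concluded from larger computations that all pair states are localized.

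On the one-particle side, a recent preprint of OpenAI \cite{O2} proves that the Anderson model on $\Z^2$ with uniformly distributed potential has pure point spectrum at every positive disorder. It makes no assertion of dynamical localization, or of uniformity in the energy. Its method relies on averaging over perturbations of rank one, whereas for two particles the potential at a site is a perturbation of infinite rank.

We show here that there is no two-particle transition in the plane, in a model whose interaction is allowed to fluctuate slightly from place to place.

\subsection{Statement of the main result}

The Hamiltonian acts in $\ell^2(\Z^2\times\Z^2)$ and has the form
\begin{equation}\label{eq:H}
H \ =\ \sum_{j=1}^2\big[-\Delta_j+\lambda V(x_j)\big]\ +\ \U(\bx),\qquad \bx=(x_1,x_2),
\end{equation}
with $\lambda>0$. We write $|\cdot|$ for the maximum norm, of sites and of configurations, and $\langle x\rangle=1+|x|$. A \emph{standard Cauchy variable} $\zeta$ has density $P(t)=1/(\pi(1+t^2))$. For real $t_0$ and $\sigma>0$, the variable $t_0+\sigma\zeta$ is called a Cauchy variable of \emph{width} $\sigma$. The assumptions are as follows.
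\begin{itemize}
\item[{\bf A1}] The variables $V(x)$ are iid, have a finite moment of some positive order, and have a density $\varrho$ which satisfies $\varrho\le C\,\varrho*P$ for some constant $C$.
\item[{\bf A2}] The interaction vanishes for $|x_1-x_2|>\ell_U$, and otherwise equals
\begin{equation}\label{eq:U}
\U(\bx)\ =\ u(x_1-x_2)+\varepsilon\,\omega_{\{x_1,x_2\}} .
\end{equation}
Here $u$ is an arbitrary even real function and $\varepsilon>0$. The $\omega$'s are standard Cauchy variables, indexed by unordered pairs, independent of each other and of $V$.
\end{itemize}
The uniform, Gaussian and Cauchy laws satisfy {\bf A1}. The choice $\ell_U=0$ gives the Hubbard interaction, with couplings $u(0)+\varepsilon\omega_x$. The operator $H$ is a multiplication operator plus a bounded one, so it is self-adjoint on the domain of the former. It commutes with the exchange of the particles, and our results include bosons and fermions.

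Let $h=-\Delta+\lambda V$ be the one-particle operator on the torus $\Lambda=(\Z/N\Z)^2$, and let $P_{\{E\}}(h)$ be its eigenprojections. We say that \emph{one particle is completely localized} if for every $p$ there is $C_p$ such that, for all odd $N$ and all $x,y\in\Lambda$,
\begin{equation}\label{eq:oneloc}
\E\Big[\sum_E\big|\langle\delta_x,P_{\{E\}}(h)\,\delta_y\rangle\big|\Big]\ \le\ C_p\,\langle x-y\rangle^{-p}.
\end{equation}
This is known to hold for large $\lambda$ \cite{AM,A}. Finally, $\dist_{\mathcal H}(\bx,\by)$ denotes the Hausdorff distance between the sets $\{x_1,x_2\}$ and $\{y_1,y_2\}$.

\begin{theorem}\label{thm:main}
Assume {\bf A1}--{\bf A2}, with arbitrary $\lambda>0$, $\varepsilon>0$, $\ell_U$ and $u$. Assume also one of the following:
\begin{enumerate}
\item[(a)] $V(x)$ is a Cauchy variable, or the sum of a Cauchy variable and an independent random variable;
\item[(b)] one particle is completely localized.
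\end{enumerate}
Then:
\begin{enumerate}
\item Almost surely, $H$ has an orthonormal basis of eigenfunctions, each of which decays faster than any power.
\item For every $p$ there is $C_p<\infty$ such that, for all $\bx,\by\in(\Z^2)^2$,
\begin{equation}\label{eq:main}
\E\Big[\sup_{\|f\|_\infty\le1}\big|\langle\delta_\bx,f(H)\,\delta_\by\rangle\big|\Big]\ \le\ C_p\,\big(1+\dist_{\mathcal H}(\bx,\by)\big)^{-p},
\end{equation}
the supremum being over Borel functions.
\end{enumerate}
\end{theorem}

With $f(H)=e^{-itH}$, the bound \eqref{eq:main} shows that all position moments of an initially localized pair stay bounded in time. Under (a), the theorem imposes no condition on the disorder strength, the interaction strength or the energy. Under (b), it says that in the plane no interaction of the form \eqref{eq:U}, however strong, destroys complete one-particle localization.

\subsection{Remarks on the assumptions and on the rate of decay}

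The theorem falls short of the question as it is usually posed in one respect: $\varepsilon$ may be arbitrarily small, but it must be positive. The fluctuations of the interaction supply the rank-one variables which the potential does not. Our constants diverge as $\varepsilon\to0$, so nothing follows for $\varepsilon=0$. For three or more particles the variables $\omega$ are again perturbations of infinite rank, and that case also remains open.

For two particles, $\dist_{\mathcal H}$ is comparable to the distance between configurations modulo exchange, which is the natural distance for this problem \cite{AW}. The decay in \eqref{eq:main} is weaker than the exponential decay which \cite{AW} provides in the perturbative regimes. The proof also gives no realistic estimate of the length at which the decay sets in.

The restriction to the plane is natural. For $d\ge3$ and weak uniform disorder, a single particle already has absolutely continuous spectrum \cite{O3}. Besides the dimension, the proof uses in an essential way that $H$ is a real matrix.

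\subsection{Comments on the proof}

Following a device used in numerical work on this problem \cite{OWM}, we project the Green function onto the configurations at which the particles interact. At a real energy this leads to a matrix $K+\U^{-1}$, where $K$ is a restriction of the Green function of the non-interacting pair. Its index set is a planar lattice with finitely many indices per site. Since the reciprocal of a Cauchy variable is a Cauchy variable, its diagonal contains independent Cauchy terms. The price is paid in $K$, whose entries have infinite range, are mutually dependent, and in general have no first moment.

Theorem~\ref{thm:planar} establishes localization for all such matrices, with constants which depend only on a few a priori bounds. We apply it twice. The first application, to a single particle, gives \eqref{eq:oneloc} under assumption (a). This in turn provides the bounds on $K$ which allow the second application, to the pair. Uniformity of the constants is needed both times, since two particles at a given total energy involve all one-particle energies.

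The proof of Theorem~\ref{thm:planar} builds on \cite{O2}. From that work we take the description by absorbing ports, the Dirichlet form of the scattering matrix, and the observation that this form decreases in the mean when a port is closed with a Cauchy variable (Lemma~\ref{lem:mono}). The plan for showing that the conductivity vanishes is also from there. It combines adapted test data, the logarithmic capacity of annuli, and a function which is analytic in a common phase. A large part of \cite{O2} serves to imitate the Cauchy law by a bounded one, and is not needed here. What is added is the screening estimate for heavy-tailed dependent kernels (Lemma~\ref{lem:screen}), a form of the vanishing argument which is uniform over such kernels (Theorem~\ref{thm:step}), and the passage to two particles. No result of \cite{O2} is used without proof.

Sections~\ref{sec:apriori}--\ref{sec:screen} collect the ingredients, and they are assembled in Section~\ref{sec:proof}.

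\section{A priori bounds and eigenfunction correlators}\label{sec:apriori}

Except in Appendix~\ref{app:spec}, we work on the torus $\Lambda=(\Z/N\Z)^2$ with $N$ odd, and all constants are independent of $N$. Differences of sites are represented in $[-N/2,N/2]^2$, and $B(x,r)=\{y:|y-x|\le r\}$.

The map
\begin{equation}\label{eq:cayley}
z=\frac{\zeta+i}{\zeta-i}
\end{equation}
takes the lower half-plane to the unit disc and $-i$ to $0$. It takes the standard Cauchy law to the uniform probability measure on the circle, which we denote by $dz$.

We shall often use the Ward identity. If $G=(A-iW)^{-1}$ with $A$ self-adjoint and $W>0$, then
\begin{equation}\label{eq:ward}
\im G=G^*WG,\qquad\text{and hence}\qquad \|W^{1/2}GW^{1/2}\|\le1 .
\end{equation}

\subsection{Fractional moments}

The first part of the next lemma is Kolmogorov's inequality. The second is a version for the disc of \cite[Lemma~3.1]{AENSS}; see also \cite{O2}.

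\begin{lemma}\label{lem:kolm}
\begin{enumerate}
\item If a rational function $\Phi$ is holomorphic in the unit polydisc and $\re\Phi\ge0$ there, then the mean of $|\Phi|^{1/2}$ over the torus is at most $\sqrt2\,|\Phi(0)|^{1/2}$.
\item There is an absolute constant $C$ such that, for every contraction $B$, matrix $T$ and vector $v$,
\begin{equation}\label{eq:kolm}
\int\big\|T(1-zB)^{-1}v\big\|^{1/2}dz\ \le\ C\,\|T\|_\HS^{1/2}\,\|v\|^{1/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\Phi|^{1/2}\le\sqrt2\,\re\Phi^{1/2}$, the first claim follows from the mean value property and Fatou's lemma. It applies to $\Phi(z)=\langle v,(1-zB)^{-1}v\rangle$. By polarization and scaling,
\[
\int|\langle v',(1-zB)^{-1}v\rangle|^{1/2}dz\le C\,\|v'\|^{1/2}\|v\|^{1/2}.
\]
Take $v'=T^*g$, with $g$ a standard complex Gaussian vector, and average over $g$. The left side becomes a fixed multiple of the left side of \eqref{eq:kolm}, and the mean of $\|T^*g\|^{1/2}$ is at most $\|T\|_\HS^{1/2}$.
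\end{proof}

Let $N_u(\bx)$ be the number of particles of $\bx$ at the site $u$. For $n\in\{1,2\}$ and $\mathcal C\subset\Lambda^n$, consider an operator on $\ell^2(\mathcal C)$ of the form
\begin{equation}\label{eq:form}
H=A+\lambda\sum_uV(u)N_u ,
\end{equation}
where $A$ is real symmetric and independent of $V$. Let $G(\bx,\by;E)$ be its Green function and $\mu_\bx$ the spectral measure of $\delta_\bx$. The following bounds correspond to \cite[Theorems~2.1 and D.1]{AW}.

\begin{lemma}\label{lem:apriori}
Under {\bf A1}, for all real $E$, all $\bx,\by\in\mathcal C$, all Borel sets $J$, and every site $u$ occupied in $\bx$,
\[
\E|G(\bx,\by;E)|^{1/2}\le C,\qquad
\E\big[\mu_\bx(J)\,\big|\,A,\ \{V(v)\}_{v\ne u}\big]\le C|J| .
\]
\end{lemma}

\begin{proof}
Let $u'$ be occupied in $\by$. By {\bf A1} we may, at the cost of a constant factor, add an independent standard Cauchy variable to $V$ at each site of $\{u,u'\}$. Let $\phi$ be a combination of $\delta_\bx$ and $\delta_\by$, and let $\eta>0$. The function $-i\langle\phi,(H-E-i\eta)^{-1}\phi\rangle$ has non-negative real part when the added variables lie in the lower half-plane. When they equal $-i$, its modulus is at most $\|\phi\|^2/\lambda$ by \eqref{eq:ward}.

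Take $\phi=\delta_\bx$ and average over the variable at $u$ alone. The mean value property bounds the conditional mean of $\im G(\bx,\bx;E+i\eta)$ uniformly in $E$ and $\eta$. This is the second claim, and it shows that a fixed $E$ is almost surely not an eigenvalue. The first claim follows from Lemma~\ref{lem:kolm}, polarization, and the limit $\eta\downarrow0$.
\end{proof}

\subsection{From the Green function to eigenfunction correlators}

The eigenfunction correlator is $Q(\bx,\by)=\sum_E|\langle\delta_\bx,P_{\{E\}}(H)\delta_\by\rangle|\le1$. It is controlled by fractional moments of the Green function \cite{A,AW}. For power-law bounds a short argument suffices.

\begin{lemma}\label{lem:corr}
Let $H$ be the one-particle operator $h$, or the operator \eqref{eq:H}, on $\Lambda$. Suppose that for some $s>0$ and every $p$,
\[
\sup_{E\in\R}\E|G(\bx,\by;E)|^s\le C_p\langle\bx-\by\rangle^{-p}.
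\]
Then $\E\,Q(\bx,\by)\le C_p'(1+\dist_{\mathcal H}(\bx,\by))^{-p}$ for every $p$.
\end{lemma}

\begin{proof}
Decreasing $s$, we may assume that $s\le1/2$ and $\E|V(0)|^s<\infty$. Let $R=\dist_{\mathcal H}(\bx,\by)\ge1$. By symmetry we may assume that $\bx$ occupies a site $u$ at distance $R$ from the particles of $\by$. Let $H'$ be obtained by replacing $V(u)$ with an independent copy, so that $H=H'+vN_u$. Let $G'$ be its Green function.

Let $(\psi_j,E_j)$ be an orthonormal eigenbasis of $H$. The spectrum of $H'$ is a finite set independent of $V(u)$, so by Lemma~\ref{lem:apriori} it almost surely has $\mu_\bx$-measure zero. Hence, whenever $\psi_j(\bx)\ne0$,
\[
|\psi_j(\by)|\ \le\ 2|v|\sum_{\bw\ni u}|G'(\by,\bw;E_j)|\,|\psi_j(\bw)| ,
\]
where $\bw\ni u$ means that $\bw$ occupies $u$. Use this for a factor $|\psi_j(\by)|^{s/2}$. By H\"older's inequality, $\sum_j|\psi_j(\by)|^{2-s}|\psi_j(\bw)|^{s}\le1$. The Schwarz inequality therefore gives
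\[
\sum_{|E_j|\le M}|\psi_j(\bx)\psi_j(\by)|\ \le\ |2v|^{s/2}\sum_{\bw\ni u}\Big(\int_{-M}^M|G'(\by,\bw;E)|^s\,\mu_\bx(dE)\Big)^{1/2}.
\]
Every $\bw$ in this sum has $|\bw-\by|\ge R$. By the Schwarz inequality and Lemma~\ref{lem:apriori}, the expectation of the right side is thus at most $C_pM^{1/2}R^{-p}$, for every $p$.

The eigenvalues with $|E_j|>M$ contribute at most $\min\{1,\|H\delta_\bx\|/M\}$, whose mean is at most $CM^{-s}$. Choose $M=R^p$.
\end{proof}

\section{Planar kernels and the non-interacting pair}\label{sec:kernels}

\subsection{Admissible kernels}

Fix $m\ge1$ and let $\I=\Lambda\times\{1,\dots,m\}$. The site of an index $a\in\I$ is denoted by $x_a$. We put $|a-b|=|x_a-x_b|$, and write $a\in B$ if $x_a\in B$.

\begin{definition}\label{def:adm}
A real symmetric random matrix $K$ indexed by $\I$ is \emph{admissible} if it is a translation covariant function of iid variables $\theta=(\theta_x)_{x\in\Lambda}$, and if there are $s_0\in(0,1)$ and constants $C_p$ such that the following hold for every $p$.
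\begin{itemize}
\item[{\bf K1}] For $a\ne b$, \ $\E|K(a,b)|^{s_0}\le C_p(1+|a-b|)^{-p}$.
\item[{\bf K2}] Let $r\ge1$. If $K'$ is computed from a family $\theta'$ which has the same law as $\theta$ and agrees with it on $B(x,2r)$, then for $a,b\in B(x,r)$,
\[
\E|K(a,b)-K'(a,b)|^{s_0}\le C_p\,r^{-p}.
\]
\end{itemize}
\end{definition}

No bound is required of the diagonal entries. This is why the results below are uniform in the energy.

\begin{theorem}\label{thm:planar}
Let $K$ be admissible, let $\sigma>0$, and let $(\zeta_a)_{a\in\I}$ be standard Cauchy variables, independent of each other and of $\theta$. Then for every $p$,
\begin{equation}\label{eq:planar}
\E\big|(K+\sigma\diag\zeta)^{-1}(a,b)\big|^{1/2}\ \le\ C\,(1+|a-b|)^{-p},
\end{equation}
where $C$ depends only on $p$, $\sigma$, $m$ and the constants in Definition~\ref{def:adm}.
\end{theorem}

The proof is given in Section~\ref{sec:proof}. The first application is to one particle; the case of a Cauchy potential is the model of Lloyd \cite{Ll}.

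\begin{corollary}\label{cor:one}
In Theorem~\ref{thm:main}, assumption (a) implies assumption (b).
\end{corollary}

\begin{proof}
Write $\lambda V(x)=\theta_x+\sigma\zeta_x$. The matrix $K=-\Delta+\diag\theta-E$ is admissible, with constants independent of $E$. Apply Theorem~\ref{thm:planar} and Lemma~\ref{lem:corr}.
\end{proof}

\subsection{Implications of one-particle localization}

Let $G_0(\bx,\by;E)$ be the Green function of $H_0=h\otimes1+1\otimes h$. For a configuration $\bx$ and an integer $1\le r\le(N-3)/2$, let $h_j$ be the one-particle operator on $B(x_j,r)$ with periodic boundary conditions. Put
\[
g^{\bx,r}=(h_1\otimes1+1\otimes h_2-E)^{-1}\delta_\bx ,
\]
extended by zero outside $B(x_1,r)\times B(x_2,r)$. It depends only on the potential in these two boxes.

\begin{lemma}\label{lem:free}
Assume {\bf A1} and \eqref{eq:oneloc}. Then for every $p$, uniformly in $E\in\R$, $\bx$ and $\by$,
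\begin{align}
\E\big|G_0(\bx,\by;E)-g^{\bx,r}(\by)\big|^{1/8}&\le C_p\,r^{-p},\label{eq:freeloc}\\
\E\big|G_0(\bx,\by;E)\big|^{1/8}&\le C_p\,\langle\bx-\by\rangle^{-p}.\label{eq:freedec}
\end{align}
\end{lemma}

\begin{proof}
Write $g=g^{\bx,r}$. Let $\partial$ be the set of configurations $\bw$ in the product box with $|\bw-\bx|=r$. Then $(H_0-E)g=\delta_\bx+e$, where $e$ is supported on $O(r^3)$ configurations and $\|e\|_\infty\le C\sum_{\bw\in\partial}|g(\bw)|$. Hence
\[
G_0(\bx,\by;E)-g(\by)=-\sum_{\bw'}e(\bw')\,G_0(\bw',\by;E).
\]
Let $d$ be the distance from $E$ to the spectrum of $h_1\otimes1+1\otimes h_2$, and let $Q_j\le1$ be the correlator of $h_j$. An expansion in eigenfunctions gives
\[
|g(\bw)|\le Q_1(x_1,w_1)\,Q_2(x_2,w_2)/d .
\]
For $\bw\in\partial$, the numerator has mean at most $C_pr^{-p}$ by \eqref{eq:oneloc}. By Lemma~\ref{lem:apriori} we have $\PP(d<t)\le Cr^4t$, so that $\E\,d^{-1/2}\le Cr^2$, and also $\E|G_0(\bw',\by;E)|^{1/2}\le C$. H\"older's inequality with exponents $2,4,4$ now yields \eqref{eq:freeloc}.

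For \eqref{eq:freedec} take $r=|\bx-\by|-1$, so that $g(\by)=0$. If $|\bx-\by|\le1$, use Lemma~\ref{lem:apriori}.
\end{proof}

\section{Conductances and their monotonicity}\label{sec:cond}

In this section and the next, the setting is that of Theorem~\ref{thm:planar}. Constants may depend on the quantities listed there. A Cauchy variable is a sum of independent Cauchy variables whose widths add. Moving one of these into the diagonal of $K$, we may assume that $\sigma\le1$.

\subsection{Absorbing states}

Let $\zeta_a(t)$, $t\ge0$, be independent standard Cauchy processes. Thus the increments of $\zeta_a$ are independent, and $\zeta_a(t)-\zeta_a(t')$ has the law of $(t-t')\zeta$. A \emph{state} is a deterministic function $w:\I\to(0,\sigma]$. With $W=\diag w$, we associate to it
\[
L_w=K+\diag\big(\zeta_a(\sigma-w_a)\big)-iW,\qquad G_w=L_w^{-1},
\]
and the $\sigma$-algebra $\F_w$ generated by $\theta$ and the $\zeta_a(t)$ with $t\le\sigma-w_a$. Lowering $w$ replaces absorption by real randomness, and the formal limit $w\equiv0$ is the matrix in \eqref{eq:planar}. A constant state is denoted by its value $\eta$.

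The \emph{conductances} of a state, and the \emph{energy} of a function $f:\I\to\R^k$, are
\begin{equation}\label{eq:energy}
c_w(a,b)=4w_aw_b|G_w(a,b)|^2,\qquad
\En_w(f)=\frac12\sum_{a,b}c_w(a,b)\,\|f_a-f_b\|^2 ,
\end{equation}
where $\|\cdot\|$ is the Euclidean norm. Since $G_w$ is symmetric, so are the conductances. By \eqref{eq:ward},
\begin{equation}\label{eq:rowsum}
\sum_bc_w(a,b)=4w_a\im G_w(a,a)\le4,\qquad \E\im G_w(a,a)\le1/\sigma .
\end{equation}
The last bound holds because averaging over $\zeta_a$ has the effect of raising $w_a$ to $\sigma$. It follows that if a random function $f$ is supported in a deterministic set $\mathbb A$ and $\|f_a\|\le M$, then
\begin{equation}\label{eq:weak}
\E\,\En_w(f)\le\frac{8M^2}{\sigma}\sum_{a\in\mathbb A}w_a .
\end{equation}

\subsection{Closing ports}

A \emph{port} of strength $s$ at the index $a$ is the column vector $\sqrt s\,\delta_a$. Several ports may sit at one index. Let $Y$ be a matrix of ports with $YY^{\mathsf T}=W$. By \eqref{eq:ward}, the scattering matrix
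\[
S=1+2i\,Y^{\mathsf T}G_wY
\]
is symmetric and unitary. For $a\ne b$, the conductance $c_w(a,b)$ is the sum of the squared moduli of the entries which connect ports at $a$ with ports at $b$.

To \emph{close} a port $j$ of strength $s_j$ is to replace its contribution $-is_j$ to the diagonal of $L_w$ by $s_j\zeta_j$. If the $\zeta_j$ are fresh standard Cauchy variables, this lowers the state accordingly. Divide the ports into retained and closed ones, and write
\[
S=\begin{pmatrix}A&T\\T^{\mathsf T}&B\end{pmatrix},\qquad Z=\diag(z_j),
\]
with $z_j$ related to $\zeta_j$ by \eqref{eq:cayley}. Note that $(\zeta_j+i)^{-1}=(1-z_j^{-1})/2i$. By the Woodbury identity, the scattering matrix of the retained ports becomes
\begin{equation}\label{eq:close}
S_Z=A+TZ(1-BZ)^{-1}T^{\mathsf T}.
\end{equation}
If there is one port at each index and all are closed, the same identity gives for the resulting inverse $G$
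\begin{equation}\label{eq:closeall}
W^{1/2}GW^{1/2}=\Xi+2i\,\Xi\,(Z^{-1}-S)^{-1}\,\Xi,\qquad \Xi=\diag\big((\zeta_j+i)^{-1}\big),
\end{equation}
and $\|\Xi\|\le1$. The inverses exist for almost all phases.

The phases $z_j$ are independent and uniform. Hence we may replace $Z$ by $zZ$ without changing its law, and average over the \emph{common phase} $z$ first. In particular, \eqref{eq:closeall} with $w\equiv\sigma$ and \eqref{eq:kolm} show that the left side of \eqref{eq:planar} is always at most $C\sigma^{-1/2}$.

The following lemma is the basic observation of \cite{O2}.

\begin{lemma}\label{lem:mono}
If $w'\le w$ are states and $f$ is bounded and $\F_w$-measurable, then
\[
\E\big[\En_{w'}(f)\,\big|\,\F_w\big]\le\En_w(f).
\]
\end{lemma}

\begin{proof}
It suffices to treat scalar $f$, and states which differ at a single index $a$. Subtracting a constant, assume that $f_a=0$. Use a port of strength $w'_b$ at each index $b$, and one more port, of strength $w_a-w_a'$, at $a$. Let $F=\diag f$. By unitarity,
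\[
\En_w(f)=\tr(F^2-FAFA^*),\qquad \En_{w'}(f)=\tr(F^2-FS_ZFS_Z^*).
\]
Here $T=v$ is a column and $B=\beta$ is a number. If $|\beta|=1$, then $v=0$ and the two energies agree. Otherwise $S_Z=A+\gamma vv^{\mathsf T}$, where $\gamma=z/(1-z\beta)$ has mean zero. Therefore
\[
\En_{w'}(f)-\En_w(f)=-2\re\big(\gamma\,v^{\mathsf T}FA^*Fv\big)-|\gamma|^2\,(v^*Fv)^2
\]
has non-positive conditional mean.
\end{proof}

\section{Screening and locality}\label{sec:screen}

Fix $q\ge1$. A state $w$ is called \emph{$(x,r)$-shielded} if $w\ge r^{-q}$ everywhere, and $w_a\ge r^{-1/4}$ whenever $r\le|x_a-x|\le2r$.

A random quantity $X$ which depends on $r\ge1$ is called \emph{negligible} if for every $p$
\[
\PP(|X|>r^{-p})\le C_{p,q}\,r^{-p},
\]
uniformly in $N$, $x$ and the states concerned. If in addition $|X|$ is bounded by a power of $r$, then each positive moment of $X$ is $O(r^{-p})$ for every $p$. The product of a negligible quantity with one which has a fractional moment bounded by a power of $r$ is negligible.

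\begin{lemma}\label{lem:screen}
If $w$ is $(x,r)$-shielded, then $\|1_{B(x,2r)^c}\,G_w\,1_{B(x,r)}\|$ is negligible.
\end{lemma}

The usual Combes--Thomas estimate \cite{CT} does not apply, because the largest entries of $K$ in a box of side $r$ may be much larger than $r$. We use a weight which is constant near the large entries. The proof is given in Appendix~\ref{app:CT}.

If $w\ge\eta$ everywhere, then $w$ is $(x,r)$-shielded for all $x$ and all $r\ge\eta^{-4}$, with $q=1$. Together with \eqref{eq:rowsum}, this gives
\begin{equation}\label{eq:tail}
\sum_{b:\,|a-b|>2r}\E\,c_w(a,b)\le C_pr^{-p}\quad(r\ge\eta^{-4}),\qquad
\sum_b\E\,c_w(a,b)\,|a-b|^3\le C\eta^{-12}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $w$ be $(x,r)$-shielded, and let $w'\ge r^{-q}$ be a state which agrees with $w$ on $B(x,6r)$. Let $c'$ be the conductances of $w'$, computed from variables $(\theta',\zeta')$ which have the same law as $(\theta,\zeta)$ and agree with them on $B(x,6r)$. Then
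\[
\sum_{a\in B(x,r)}\sum_b|c_w(a,b)-c'(a,b)|
\]
is negligible.
\end{lemma}

\begin{proof}
Let $L'$ and $G'$ be the matrices of the second system. Put $\Psi=G_w1_{B(x,r)}$ and $P=1_{B(x,3r)}$. Then
\[
L'P\Psi-1_{B(x,r)}=P(K'-K)P\Psi-PK(1-P)\Psi+(1-P)K'P\Psi .
\]
We have $\|\Psi\|\le r^q$, and by Lemma~\ref{lem:screen} the part of $\Psi$ outside $B(x,2r)$ is negligible. The first term on the right is negligible by {\bf K2}. So is the second, since by {\bf K1} the norm of $PK(1-P)$ has a fractional moment of order $O(r^2)$. In the third term, the same reasoning applies to the part of $\Psi$ outside $B(x,2r)$. The remaining part involves only entries $K'(a,b)$ with $|a-b|>r$, and is negligible by {\bf K1}.

Since $\|G'\|\le r^q$, it follows that $G'1_{B(x,r)}-\Psi$ is negligible. This proves the claim, because the states agree on $B(x,2r)$ and both Green functions are negligible outside it.
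\end{proof}

The \emph{conductivity} at absorption $\eta\in(0,\sigma]$ is
\begin{equation}\label{eq:D}
D(\eta)=\frac14\sum_{a:\,x_a=0}\ \sum_b\E\,c_\eta(a,b)\,\|x_b\|^2 .
\end{equation}
By \eqref{eq:tail}, $D(\sigma)\le\overline D$ for a constant $\overline D\ge1$. We call a smooth, compactly supported function $\Phi$ on $\R^2$ \emph{radial} if it has the form $\psi(\|x\|)$ or $x\,\psi(\|x\|)$.

\begin{lemma}\label{lem:smooth}
Let $\Phi$ be radial, and let $f_a=\Phi((x_a-x)/L)$, where $L\ge1$ and the support of $\Phi(\cdot/L)$ has diameter at most $N/2$. Then
\[
\Big|\,\E\,\En_\eta(f)-D(\eta)\int\|\nabla\Phi\|^2\,\Big|\ \le\ C_\Phi\,\eta^{-12}L^{-1}.
\]
\end{lemma}

\begin{proof}
In \eqref{eq:energy}, replace $f_b-f_a$ by its first-order Taylor approximation at $x_a$. This changes $\|f_a-f_b\|^2$ by $O(|a-b|^3L^{-3})$, and only if $a$ or $b$ lies in a set of $O(L^2)$ indices. By \eqref{eq:tail} the total error has the stated size. Translation invariance turns the main term into a Riemann sum, with an error of the same size. Finally, for radial $\Phi$ one has $\int\partial_i\Phi\cdot\partial_j\Phi=\frac12\delta_{ij}\int\|\nabla\Phi\|^2$.
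\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{The decrease of the conductivity}

The dimension enters through the following statement. The conductivity drops by a definite amount whenever the absorption is lowered far enough.

\begin{theorem}\label{thm:step}
For every $\delta\in(0,1)$ there is $\gamma>0$ with the following property. For every $\eta\in(0,\sigma]$ there are $\eta'\in(0,\eta)$ and $N_0$ such that, for $N\ge N_0$,
\[
\delta\le D(\eta)\le\overline D\qquad\Longrightarrow\qquad D(\eta')\le D(\eta)-\gamma .
\]
The numbers $\gamma$, $\eta'$ and $N_0$ depend on $K$ only through $m$ and the constants in Definition~\ref{def:adm}.
\end{theorem}

We postpone the proof to Subsection~\ref{sub:step}. Starting from $\eta=\sigma$, the theorem can be applied at most $\overline D/\gamma$ times before $D$ falls below $\delta$. Thus there are $\eta_*(\delta)>0$ and $N_*(\delta)$ such that, for $N\ge N_*(\delta)$,
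\begin{equation}\label{eq:small}
D(\eta)<\delta\quad\text{for some }\eta\in[\eta_*(\delta),\sigma].
\end{equation}

\subsection{From small conductivity to decay}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Fix $p$. The number $\delta$ will be chosen below, depending only on $p$. Consider indices $a_0,b_0$, and put $x=x_{a_0}$ and $R=|a_0-b_0|$. By the bound noted after \eqref{eq:closeall}, we may assume that $R$ is as large as we wish. Then $N\ge N_*(\delta)$, and we fix $\eta$ as in \eqref{eq:small}. Put
\[
\eta'=R^{-4p-2},\qquad r_k=50^k\lceil\sqrt R\,\rceil\quad(0\le k\le k_*),
\]
where $k_*$ is the largest integer with $r_{k_*}\le R/2$. Thus $k_*\ge\log R/(3\log50)$. Let $w^k$ be the state which equals $\eta$ at $a_0$ and outside $B(x,r_k)$, and equals $\eta'$ at the remaining indices. Define
\[
t_k=\Big(\sum_{b\notin B(x,r_k)}c_{w^k}(a_0,b)\Big)^{1/2}\le2 .
\]
All the radii lie between $\sqrt R$ and $R$. Hence Section~\ref{sec:screen} applies with $q=8p+4$, and the errors which it produces are $O(R^{-p})$ in the mean.

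\emph{Step 1: one more ring.} Let $w^\circ$ agree with $w^{k+1}$, except that it equals $\eta$ on the belt $\{r_k<|y-x|\le7r_k\}$. Then $w^{k+1}\le w^\circ\le w^k$. The state $w^{k+1}$ is obtained from $w^\circ$ by closing a port of strength $\eta-\eta'$ at each index of the belt.

By \eqref{eq:close}, the vector of amplitudes from $a_0$ to the ports outside $B(x,r_{k+1})$ is then a sum of two terms. The first is the direct amplitude in the state $w^\circ$. It is negligible by Lemma~\ref{lem:screen} with $r=r_k+1$. The second is $T_1Z(1-BZ)^{-1}v$. Here $v$ is the amplitude from $a_0$ to the closed ports, and $T_1$ is the amplitude from these to the outside. By Lemma~\ref{lem:local}, $\|v\|^2\le t_k^2$ up to a negligible error.

Let $\chi_a=\Phi((x_a-x)/r_k)$, where $\Phi$ is a fixed radial function with values in $[0,1]$, equal to $1$ for $\|y\|\le20$ and to $0$ for $\|y\|\ge40$. Then
\[
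\|T_1\|_\HS^2\le\En_{w^\circ}(\chi)\le Cr_k^2 .
\]
Average over the common phase with \eqref{eq:kolm}. Then condition on $\F_{w^k}$, and use Jensen's inequality and Lemma~\ref{lem:mono}. The result is
\begin{equation}\label{eq:ring}
\E\,t_{k+1}^{1/2}\le C\,\E\big[t_k^{1/2}\,\En_{w^k}(\chi)^{1/4}\big]+O(R^{-p}),
\end{equation}
with an absolute constant $C$.

\emph{Step 2: decoupling.} Let $t_k'$ be the value of $t_k$ after all variables outside $B(x,7r_k)$ are resampled. By Lemma~\ref{lem:local}, $t_k-t_k'$ is negligible. Let $\En''$ be the energy of $\chi$ in the constant state $\eta$, after all variables inside $B(x,7r_k)$ are resampled independently. Then $t_k'$ and $\En''$ are independent.

We claim that $\En_{w^k}(\chi)-\En''$ is negligible. The terms of \eqref{eq:energy} with an index in the annulus $\{14r_k<|y-x|\le40r_k\}$ are compared by Lemma~\ref{lem:local}, centered at that index and with $r=r_k$. Every other non-zero term connects $B(x,14r_k)$ to the complement of $B(x,40r_k)$. In both systems the sum of such terms is negligible by Lemma~\ref{lem:screen}.

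By Lemma~\ref{lem:smooth}, $\E\,\En''\le2\delta\int\|\nabla\Phi\|^2$ for large $R$. Thus \eqref{eq:ring} gives
\[
\E\,t_{k+1}^{1/2}\le C_0\,\delta^{1/4}\,\E\,t_k^{1/2}+O(R^{-p}),
\]
where $C_0$ is an absolute constant. Choose $\delta$ so that $C_0\delta^{1/4}\le50^{-3p}$; we may assume that $p\ge1$. Iteration yields $\E\,t_{k_*}^{1/2}=O(R^{-p})$.

\emph{Step 3: closing all ports.} In the state $w^{k_*}$ use one port at each index. Let $I$ be the set of ports in $B(x,r_{k_*})$, and $O$ the set of the others. By \eqref{eq:closeall}, the matrix element in \eqref{eq:planar} is at most $2/\eta$ times the modulus of the $(b_0,a_0)$ entry of $(Z^{-1}-S)^{-1}$. The $OI$ block of this inverse is
\[
(Z_O^{-1}-S')^{-1}\,S_{OI}\,(Z_I^{-1}-S_{II})^{-1},
\]
where $S'$ is the unitary matrix obtained by closing the ports in $I$. It does not depend on $Z_O$. Apply \eqref{eq:kolm} to the common phase of $Z_O$, and then to that of $Z_I$. This bounds the left side of \eqref{eq:planar} by $C\eta^{-1/2}\,\E\|S_{OI}\|_\HS^{1/2}$.

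The port $a_0$ contributes $t_{k_*}^2$ to $\|S_{OI}\|_\HS^2$. By \eqref{eq:rowsum}, the other ports of $I$ contribute at most $CR^2\eta'=CR^{-4p}$ in the mean. This proves \eqref{eq:planar}.
\end{proof}

\subsection{The interacting pair}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:one} we may assume \eqref{eq:oneloc}. Consider $H$ on a torus with $N>2\ell_U+1$, and fix $E\in\R$.

Choose one vector $y$ from each pair $\pm y$ with $|y|\le\ell_U$. The unordered interacting pairs $\{x,x+y\}$ are then labelled by indices $a=(x,y)$, with site $x_a=x$. Let $e_a^\pm$ be the normalized symmetric and antisymmetric combinations of $\delta_{(x,x+y)}$ and $\delta_{(x+y,x)}$. For $y=0$ only $e^+_a$ is present. The interaction is diagonal in these vectors, with values $\U_a$.

Let $G_0=(H_0-E)^{-1}$. In each of the two symmetry sectors, the Woodbury identity gives
\begin{equation}\label{eq:wood}
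(H-E)^{-1}=G_0-\sum_{a,b}G_0\,|e_a^\pm\rangle\,M^\pm(a,b)\,\langle e_b^\pm|\,G_0 ,
\end{equation}
where $M^\pm$ is the inverse of the matrix
\begin{equation}\label{eq:strip}
\langle e_a^\pm,G_0\,e_b^\pm\rangle+\delta_{ab}\,\U_a^{-1}.
\end{equation}
The variable $\U_a^{-1}$ is a Cauchy variable of width $\varepsilon/(u(y)^2+\varepsilon^2)$. Let $\sigma$ be the least of these widths, and write $\U_a^{-1}=\xi_a+\sigma\zeta_a$ with independent summands. Then \eqref{eq:strip} has the form $K^\pm+\sigma\diag\zeta$. The matrix $K^\pm$ is a real symmetric, covariant function of the iid variables $\theta_x=(V(x),(\xi_a)_{x_a=x})$.

It is admissible with $s_0=1/8$, and with constants independent of $E$ and $N$. Indeed, {\bf K1} follows from \eqref{eq:freedec}. For {\bf K2}, the case of bounded $r$ is covered by Lemma~\ref{lem:apriori}, and there is nothing to prove if $B(x,2r)=\Lambda$. In the remaining case, approximate each entry by \eqref{eq:freeloc} with radius $\lfloor r/2\rfloor$. For $r\ge2\ell_U+2$ the approximation depends only on the potential in $B(x,2r)$, so it is the same for $K$ and $K'$.

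Theorem~\ref{thm:planar} therefore gives $\E|M^\pm(a,b)|^{1/2}\le C_p(1+|a-b|)^{-p}$. Insert this and \eqref{eq:freedec} into \eqref{eq:wood}, and apply H\"older's inequality to the three factors of each term. If $\bx_a$ denotes the configuration $(x_a,x_a)$, we obtain, for every $p$,
\[
\E|G(\bx,\by;E)|^{1/24}\le C_p\langle\bx-\by\rangle^{-p}+C_p\sum_{a,b}\big(\langle\bx-\bx_a\rangle\langle\bx_a-\bx_b\rangle\langle\bx_b-\by\rangle\big)^{-p}.
\]
The right side decays faster than any power of $|\bx-\by|$, uniformly in $E$ and $N$. By Lemma~\ref{lem:corr},
\begin{equation}\label{eq:Qfinal}
\E\,Q(\bx,\by)\le C_p\big(1+\dist_{\mathcal H}(\bx,\by)\big)^{-p}
\end{equation}
on all these tori. Both assertions of the theorem follow, as explained in Appendix~\ref{app:spec}.
\end{proof}

\subsection{Proof of the decrease of the conductivity}\label{sub:step}

We now prove Theorem~\ref{thm:step}. The idea is to remove almost all absorption from a periodic array of wide annuli. The linear function then fails to be harmonic in the holes of the annuli, by an amount which we bound from below. Correcting it there lowers the energy, and this gain persists when the remaining absorption is removed.

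Fix $\delta$ and $\eta$, and assume that $\delta\le D(\eta)\le\overline D$. There are two integer parameters. The ratio $\kappa\ge10$ will depend only on $\delta$ and $\overline D$. The length $\ell$ is chosen last, and $o(\cdot)$ refers to $\ell\to\infty$. All estimates are uniform over kernels with given constants. Put
\[
\eta'=\ell^{-5},\qquad L=\ell^{61},\qquad N\ge N_0=20L .
\]

Let $x_i$ be the points of $3\kappa^2\ell\,\Z^2$ for which $B(x_i,\kappa^2\ell)\subset B(0,L)$. Their number $n_*$ is at least $(L/3\kappa^2\ell)^2$. To each we attach a \emph{core} $B(x_i,\ell)$ and a \emph{zone} $\mathcal Z_i=B(x_i,\kappa^2\ell)\setminus B(x_i,\ell)$. Let $w$ be the state which equals $\eta'$ on all the zones and $\eta$ elsewhere.

Fix a radial function $\Phi:\R^2\to\R^2$ with $\Phi(y)=y$ for $\|y\|\le2$ and $\Phi(y)=0$ for $\|y\|\ge3$. Put $c_\Phi=\int\|\nabla\Phi\|^2$, and
\[
f_a=L\,\Phi(x_a/L),\qquad g^i_a=(x_a-x_i)\,1[a\in B(x_i,\ell)] .
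\]
Thus $f_a=x_a$ on $B(0,L)$. The failure of $f$ to be harmonic in the $i$-th core is measured by the bilinear form associated with the energy:
\begin{equation}\label{eq:J}
J_i=\En_w(f,g^i)=\sum_ag^i_a\cdot\sum_bc_w(a,b)\,(f_a-f_b).
\end{equation}

\begin{lemma}\label{lem:J}
If $\kappa\ge\kappa_0(\delta,\overline D)$, then $\E|J_i|\ge\delta\ell^2/8$ for all sufficiently large $\ell$ and all $i$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $\tilde g^i_a=\ell\,\Phi((x_a-x_i)/\ell)$. By Lemmas~\ref{lem:mono} and~\ref{lem:smooth}, $\E\,\En_w(\tilde g^i)\le(c_\Phi\overline D+o(1))\ell^2$. The difference $\tilde g^i-g^i$ is supported in $\mathcal Z_i$, so by \eqref{eq:weak} its mean energy is $O(\ell^4\eta')$. Hence, for large $\ell$,
\[
\E\,\En_w(g^i)\le C_1\ell^2,\qquad C_1=2c_\Phi\overline D+1 .
\]
Define the $\F_w$-measurable function
\[
\tilde f=f-t\sum_i\operatorname{sign}(J_i)\,g^i,\qquad t=\frac{\delta}{16C_1}.
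\]
The cores are disjoint, so a pair of indices meets at most two of them. Therefore
\[
\En_w(\tilde f)\le\En_w(f)-2t\sum_i|J_i|+2t^2\sum_i\En_w(g^i).
\]
Take expectations and use Lemma~\ref{lem:J}. Applying Lemma~\ref{lem:mono} twice, first to $\tilde f$ and then to $f$, we get
\begin{equation}\label{eq:gain}
\E\,\En_{\eta'}(\tilde f)\ \le\ \E\,\En_w(\tilde f)\ \le\ \E\,\En_\eta(f)-\frac{\delta^2}{128\,C_1}\,n_*\ell^2 .
\end{equation}

In the constant state $\eta'$ the correction carries almost no energy. Indeed, by \eqref{eq:weak},
\[
\E\,\En_{\eta'}(f-\tilde f)=O(\ell^2L^2\eta')=o(L^2).
\]
Since $(\E\,\En_{\eta'}(\cdot))^{1/2}$ is a seminorm, we may replace $\tilde f$ by $f$ on the left of \eqref{eq:gain}, with an error $o(L^2)$. As $(\eta')^{-12}/L=1/\ell$, Lemma~\ref{lem:smooth} applies to both sides. It gives
\[
c_\Phi D(\eta')\le c_\Phi D(\eta)-\frac{\delta^2}{128\,C_1\cdot9\kappa^4}+o(1).
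\]
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:J}]
Fix $i$. Subtracting the constant $x_i$ from $f$, which does not affect \eqref{eq:J}, we arrange that $f=g^i$ on the core. Let $w^\circ$ be obtained from $w$ by restoring the absorption $\eta$ on the \emph{belt}
\[
\{y:\ \kappa\ell\le|y-x_i|\le2\kappa\ell\}\subset\mathcal Z_i .
\]
Represent $w^\circ$ by a retained port of strength $w_a$ at every index $a$, and a further port of strength $\eta-\eta'$ at every index of the belt. Closing the latter ports produces $w$. Let $A,T,B$ be the corresponding blocks of the scattering matrix of $w^\circ$.

\emph{Step 1: an analytic function.} Condition on $\F_{w^\circ}$ and on the phases $Z$, and let $S(z)=S_{zZ}$ be given by \eqref{eq:close}. For $|z|<1$ the corresponding closing values lie in the lower half-plane. Thus $S(z)$ is a rational function which is bounded in the disc and unitary on the circle, with $S(0)=A$.

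Let $F_\nu$, $\nu=1,2$, be the diagonal matrices of the two components of $f$, and let $P$ be the projection on the core. Define
\[
J(z)=\sum_\nu\tr\Big[PF_\nu\big(F_\nu-S(z)^{-1}F_\nu\,S(z)\big)\Big].
\]
On the circle $S(z)^{-1}=S(z)^*$, and $J(z)$ is the value of \eqref{eq:J} for the phases $zZ$. The product $J(z)\det S(z)$ is a polynomial in the entries of $S(z)$. It is therefore bounded and analytic in the disc. Since $|\det S(z)|=1$ on the circle, the mean value property gives
\begin{equation}\label{eq:submean}
\int|J(z)|\,dz\ \ge\ |\det A|\,|J(0)|
\end{equation}
whenever $A$ is invertible. The expectation of the left side is $\E|J_i|$.

\emph{Step 2: the value at the center.} Introduce
\begin{gather*}
\tau=\|T\|_\HS^2,\qquad
\rho^2=\sum_{a\in\text{core}}\ \sum_{b\notin\text{core}}|A_{ba}|^2\,|x_b-x_i|^2,\\
\En_{\rm core}=\frac12\sum_{a,b\in\text{core}}c_{w^\circ}(a,b)\,\|x_a-x_b\|^2 ,
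\end{gather*}
and suppose that $\tau\le1/2$. From $AA^*=1-TT^*$ we get
\[
|\det A|^2\ge1-\tau,\qquad A^{-1}=A^*(1+\Theta),
\]
where $\Theta=T(1-T^*T)^{-1}T^*\ge0$ and $\tr\Theta\le2\tau$.

Write $F_\nu=F_\nu'+F_\nu''$ with $F_\nu'=PF_\nu$. Then $J(0)$ is the sum over $\nu$ of
\[
\tr\big(F_\nu'^2-F_\nu'A^*F_\nu'A\big)-\tr\big(F_\nu'A^*F_\nu''A\big)
-\tr\big(F_\nu'A^*\Theta F_\nu'A\big)-\tr\big(F_\nu'A^*\Theta F_\nu''A\big).
\]
Since $A$ is a symmetric contraction, the first terms add up to at least $\En_{\rm core}$. We have $\|F'_\nu\|\le\ell$ and $\|f_b\|\le C|x_b-x_i|$. Hence the other three terms are bounded in modulus by $C\rho^2$, $2\ell^2\tau$ and $C\ell\rho$ respectively. For the last bound, note that $\|F_\nu''AP\|\le C\rho$. Thus
\begin{equation}\label{eq:center}
|J(0)|\ \ge\ \En_{\rm core}-4\ell^2\tau-C(\rho^2+\ell\rho).
\end{equation}

\emph{Step 3: the belt is weakly coupled to the retained ports.} There is a radial function $\chi$ which equals $1$ for $\kappa\le\|y\|\le3\kappa$, vanishes for $\|y\|\le2$ and for $\|y\|\ge\kappa^2$, and satisfies
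\[
\int\|\nabla\chi\|^2\le C/\log\kappa .
\]
One takes a smooth function of $\log\|y\|$. This is the place where the recurrence of the plane is used.

Evaluated at $(x_a-x_i)/\ell$, the function $\chi$ is $1$ on the belt and $0$ outside $\mathcal Z_i$. Its energy in the state $w^\circ$ therefore bounds the contribution to $\tau$ of the retained ports outside $\mathcal Z_i$. A retained port at an index $b\in\mathcal Z_i$ contributes at most $4\eta'\im G_{w^\circ}(b,b)$. By Lemmas~\ref{lem:mono} and~\ref{lem:smooth}, and \eqref{eq:rowsum},
\[
\E\,\tau\le C\overline D/\log\kappa+o(1).
\]
We choose $\kappa_0$ so that, for $\kappa\ge\kappa_0$ and large $\ell$, $\PP(\tau>\delta/16)\le1/4$.

\emph{Step 4: the belt screens the core.} By \eqref{eq:rowsum}, the indices $b\in\mathcal Z_i$ contribute $O(\ell^4\eta')=o(1)$ to $\E\rho^2$. The state $w^\circ$ is $(x_i,\kappa\ell)$-shielded with $q=5$. Hence the indices with $\kappa^2\ell<|x_b-x_i|\le\ell^{21}$ contribute $o(1)$, by Lemma~\ref{lem:screen}. The remaining ones contribute $o(1)$ by \eqref{eq:tail}, applied with $\eta'$ in place of $\eta$. Thus $\PP(\rho>1)=o(1)$.

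\emph{Step 5: the core carries energy.} Let $r=\ell^{1/10}$. For $x\in B(x_i,\ell/2)$ put
\[
e_x=\frac12\sum_{a:\,x_a=x}\ \sum_{b:\,|a-b|\le r}c_{w^\circ}(a,b)\,\|x_a-x_b\|^2\ \le\ Cr^2 .
\]
Then $\En_{\rm core}\ge\sum_xe_x$. We use Lemma~\ref{lem:local}, with $q=50$, in two ways. First, comparison with the constant state $\eta$, together with \eqref{eq:tail}, shows that $\E\,e_x=2D(\eta)+o(1)$. Second, $e_x$ changes negligibly when the variables outside $B(x,6r)$ are resampled. Hence for $|x-x'|>12r$ the covariance of $e_x$ and $e_{x'}$ is smaller than any power of $1/\ell$.

Consequently $\sum_xe_x$ has mean at least $(2\delta-o(1))\ell^2$, and variance $O(\ell^2r^6)=o(\ell^4)$. It follows that $\PP(\En_{\rm core}<\delta\ell^2)=o(1)$.

For large $\ell$, the three bounds $\tau\le\delta/16$, $\rho\le1$ and $\En_{\rm core}\ge\delta\ell^2$ thus hold together with probability at least $1/2$. On this event $|\det A|\ge1/2$, and $|J(0)|\ge\delta\ell^2/2$ by \eqref{eq:center}. The lemma follows from \eqref{eq:submean}.
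\end{proof}

\bigskip
\appendix
\noindent{\Large\bf Appendix}

\section{A Combes--Thomas estimate for heavy-tailed kernels}\label{app:CT}

\begin{proof}[Proof of Lemma~\ref{lem:screen}]
We may assume that $r$ is large and that $B(x,2r)\ne\Lambda$. Fix $p$, and let $l=\lceil r^{s_0/16}\rceil$.

\emph{Bad sites are sparse.} Call a site $y$ \emph{bad} if, for some index $a$ with $x_a=y$,
\[
\sum_{b\ne a:\ |a-b|\le l}|K(a,b)|>r^{1/4}.
\]
By {\bf K1}, the probability that this sum exceeds $r^{1/4}/2$ is at most $Cr^{-s_0/4}$. By {\bf K2}, the sum changes negligibly when $\theta$ is resampled outside $B(y,2l)$. For sites at mutual distances greater than $4l$, independent resamplings make these sums independent. The probability that $n$ given such sites are all bad is therefore at most $(Cr^{-s_0/4})^n$, up to an error smaller than any power of $1/r$.

Put $k=22nl$. The number of $n$-tuples of sites which lie in a ball $B(y,2k)$ with $y\in B(x,2r)$ is at most $C_n\,r^{2+ns_0/8}$. For a sufficiently large fixed $n$, the following thus holds with probability $1-O(r^{-p})$:
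\begin{enumerate}
\item[(i)] None of these balls contains $n$ bad sites at mutual distances greater than $4l$.
\end{enumerate}
By {\bf K1}, the following also holds with probability $1-O(r^{-p})$:
\begin{enumerate}
\item[(ii)] The sum of $|K(a,b)|$ over $a\in B(x,2r)$ and $|a-b|>l$ is at most $r^{-p-2q-2}$.
\end{enumerate}
The rest of the argument is deterministic, assuming (i) and (ii).

\emph{The weight.} Let $\mathcal B$ be the set of sites within distance $l$ of a bad site. By (i), for $y\in B(x,2r)$ the set $\mathcal B\cap B(y,k)$ is covered by $n$ balls of radius $5l$. Put
\[
\Sigma=\{y:\ 5r/4\le|y-x|\le7r/4\}\setminus\mathcal B .
\]
Consider paths whose steps have length one in the maximum norm. Let $d(y)$ be the least number of sites of $\Sigma$ on such a path from $x$ to $y$. Then $|d(y)-d(y')|\le|y-y'|$, and $d$ is constant on every connected set disjoint from $\Sigma$. In particular, it vanishes on $B(x,r)$ and is constant outside $B(x,7r/4)$.

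This constant is at least $r/8$. To see it, take a self-avoiding path across the shell $\{5r/4\le|y-x|\le7r/4\}$. It contains at least $r/(4k)$ consecutive pieces within the shell, each running from a site $y$ until it first reaches distance $k$ from $y$. Along such a piece the distance from $y$ takes all the values $1,\dots,k$. At most $n(10l+1)\le k/2$ of these values can be attained in $\mathcal B$. Each piece therefore contains at least $k/2$ sites of $\Sigma$, not counting its starting point.

Define
\[
\varphi_a=(p+q+1)\log r\cdot\min\{1,\ 8d(x_a)/r\}.
\]
We claim that, for every index $a$,
\begin{equation}\label{eq:CT}
\sum_b|K(a,b)|\,|\sinh(\varphi_a-\varphi_b)|\ \le\ w_a/2 .
\end{equation}
A term vanishes unless $a$ or $b$ lies in $B(x,2r)$. By (ii), the terms with $|a-b|>l$ thus add up to at most $r^{-q-1}\le w_a/4$. The terms with $|a-b|\le l$ vanish if $x_a$ is bad, or if $|x_a-x|\notin[r,2r]$, since in these cases $B(x_a,l)$ is disjoint from $\Sigma$. In the remaining case they add up to at most
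\[
C\,r^{1/4}\,\frac{l\log r}{r}\ \le\ \frac{r^{-1/4}}4\ \le\ \frac{w_a}4 .
\]
This proves \eqref{eq:CT}.

\emph{Conclusion.} The antisymmetric part of $e^\varphi Ke^{-\varphi}$ has the entries $K(a,b)\sinh(\varphi_a-\varphi_b)$. By \eqref{eq:CT} and the Schur test,
\[
-\im\langle\psi,e^\varphi L_we^{-\varphi}\psi\rangle\ \ge\ \tfrac12\langle\psi,W\psi\rangle\ \ge\ \tfrac12\,r^{-q}\|\psi\|^2 .
\]
Hence $\|e^\varphi G_we^{-\varphi}\|\le2r^q$, and so $\|1_{B(x,2r)^c}\,G_w\,1_{B(x,r)}\|\le2r^{-p-1}\le r^{-p}$.
\end{proof}

\section{From eigenfunction correlators to the infinite lattice}\label{app:spec}

The deduction of Theorem~\ref{thm:main} from \eqref{eq:Qfinal} is standard \cite{A,AW}. We include it for completeness.

Realize the operators on the tori with the same random variables as $H$, using fresh variables for the pairs which straddle the boundary. Finitely supported vectors form a core for $H$, and on each of them the torus operators eventually agree with $H$. They therefore converge to $H$ in the strong resolvent sense. Consequently their complex spectral measures for the pair $\delta_\bx,\delta_\by$ converge weakly to the corresponding measure $\mu_{\bx,\by}$ of $H$.

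On the torus, $Q(\bx,\by)$ is the total variation of this measure. Total variation is lower semicontinuous under weak convergence. By Fatou's lemma, the bound \eqref{eq:Qfinal} thus passes to
\[
|\mu_{\bx,\by}|(\R)=\sup_{\|f\|_\infty\le1}|\langle\delta_\bx,f(H)\delta_\by\rangle| ,
\]
which is \eqref{eq:main}.

It follows that almost surely, for all $\bx$ and $p$,
\begin{equation}\label{eq:as}
\sum_\by\langle\by\rangle^p\,|\mu_{\bx,\by}|(\R)<\infty .
\end{equation}
In particular, the weight of $e^{-itH}\delta_\bx$ outside a large box is small uniformly in $t$. By the RAGE theorem, each $\delta_\bx$ lies in the pure point subspace. The vectors $P_{\{E\}}(H)\delta_\bx$ span the eigenspaces, and by \eqref{eq:as} they decay faster than any power. The Gram--Schmidt procedure preserves this property, and yields the required basis.

\end{document}
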